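\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{defi}{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Td{\mathbb{T}^d}
\def\div{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\e{\varepsilon}
\numberwithin{equation}{section}

\title[Exact ranges of non-uniqueness]{The exact range of non-uniqueness for the transport and transport-diffusion equations with Sobolev vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study non-uniqueness of densities in $C_tL^p_x$ for incompressible fields in $C_tL^{p'}_x\cap C_tW^{1,\tilde p}_x$ on $\mathbb T^d$. For the transport equation we extend the flexibility theorem of Modena and Sattig to every pair of exponents not excluded by the known uniqueness theorems. This includes the endpoint $(p,\tilde p)=(1,d)$ and proves a conjecture of Huysmans. For the transport-diffusion equation we determine all the pairs for which uniqueness fails. In that case the DiPerna--Lions condition turns out to be sharp when $p'<d$ and $\tilde p<d/2$. In particular, there are exponents for which uniqueness holds without diffusion and fails with it.
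\end{abstract}

\maketitle

\section{Introduction}

We consider, on the torus $\Td=\R^d/\Z^d$ with $d\ge2$, the transport equation
\begin{equation}\label{eq:T}
\partial_t\rho+\div(\rho u)=0,\qquad \div u=0,
\end{equation}
and the transport-diffusion equation
\begin{equation}\label{eq:TD}
\partial_t\rho+\div(\rho u)=\Delta\rho,\qquad \div u=0 .
\end{equation}
Let $p,\tilde p\in[1,\infty)$ and write $C_tX=C([0,T],X(\Td))$. For either equation, we say that \emph{uniqueness fails for $(p,\tilde p)$} if some incompressible field
\[ u\in C_tL^{p'}\cap C_tW^{1,\tilde p} \]
admits two different distributional solutions in $C_tL^p$ with the same initial datum. Modena and Sattig \cite{MSa} proved that this happens for \eqref{eq:T} when
\begin{equation}\label{eq:MS}
\frac1p+\frac1{\tilde p}>1+\frac1d,
\end{equation}
and for \eqref{eq:TD} when moreover $p'<d$. Our aim is to find the exact range for both equations.

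\begin{thm}\label{thm:T}
Uniqueness for \eqref{eq:T} fails for $(p,\tilde p)$ if and only if
\begin{equation}\label{eq:range}
\frac1{\tilde p}+\frac{d-1}{dp}>1\qquad\text{or}\qquad (p,\tilde p)=(1,d).
\end{equation}
If $p=1$, the field can be taken continuous on $[0,T]\times\Td$.
\end{thm}

\begin{rem}
The necessity of \eqref{eq:range} is due to \cite{CS,H}, and the sufficiency of the strict inequality to \cite{BCK}. The new case in Theorem~\ref{thm:T} is the endpoint. It comes from Theorem~\ref{thm:flex}, which gives flexibility in the whole range \eqref{eq:range}. The range for \eqref{eq:TD} is different and is given in Theorem~\ref{thm:TD}.
\end{rem}

\subsection{Background}

DiPerna and Lions \cite{DL} proved uniqueness for \eqref{eq:T} when $\tilde p\ge p'$, and their argument also applies to \eqref{eq:TD}. Ambrosio \cite{A} treated $BV$ fields and bounded densities. The first counterexamples with incompressible Sobolev fields were found by Modena and Sz\'ekelyhidi \cite{MSz1,MSz2} by convex integration. Their range was enlarged to \eqref{eq:MS} in \cite{MSa}. Cheskidov and Luo \cite{CL} reached the DiPerna--Lions exponents with densities and fields that are only integrable in time, which is a different class from ours.

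Bru\`e, Colombo and De Lellis \cite{BCDL} showed that nonnegative solutions of \eqref{eq:T} are unique if $\frac1{\tilde p}+\frac{d-1}{dp}<1$. Building on work of Kumar \cite{K}, Bru\`e, Colombo and Kumar \cite{BCK} gave a self-similar counterexample under the opposite strict inequality. Very recently Colombo and Sorella \cite[Theorem 1.1]{CS} and Huysmans \cite[Theorem 1.1]{H} proved the following: if \eqref{eq:range} does not hold and $u\in L^1_tW^{1,\tilde p}$ is incompressible, then solutions of \eqref{eq:T} in $L^\infty_tL^p$, of any sign, are unique. Three questions remain.

\begin{enumerate}[(a)]
\item \emph{The endpoint.} Huysmans \cite[Conjecture 1.4]{H} conjectures that some $u\in C([0,3],W^{1,d})$ admits a nonzero solution $\rho\in C([0,3],L^1)$ with $\rho\ge-1$, supported in $1\le t\le2$. In \cite[Remark 1.2]{CS} it is stated, without proof, that the method of \cite{BCK} can be adapted to give non-uniqueness in $L^\infty_tL^1$ with $\nabla u\in L_t^\infty L^{d,s}$, $s>1$.
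\item \emph{Flexibility.} In the range \eqref{eq:MS}, every smooth density of zero mean can be approximated by solutions \cite[Theorem 1.2]{MSa}. The example of \cite{BCK} gives no such statement. Colombo, Colombo and Kumar \cite{CCK} prescribe the profile $\|\rho(t)\|_{L^p}$ approximately, for $d\ge3$ and exponents slightly beyond \eqref{eq:MS}. They ask whether the range of \cite{BCK} can be reached.
\item \emph{Diffusion.} For \eqref{eq:TD} in our class we know of no counterexample beyond those of \cite{MSa}. See \cite{BCC,CLiu} for the literature and for results in other classes.
\end{enumerate}

\subsection{Flexibility in the optimal range}

Given $p\in[1,\infty)$, define $q\in(1,d]$ and the set $\mathcal P$ by
\[
\frac1q+\frac{d-1}{dp}=1,\qquad
\mathcal P:=\begin{cases}[1,q)&\text{if }p>1,\\ \{d\}&\text{if }p=1.\end{cases}
\]

\begin{thm}\label{thm:flex}
Let $p\in[1,\infty)$ and $\e>0$. Let $\bar\rho,\bar u$ be smooth on $[0,T]\times\Td$, with $\div\bar u=0$ and $\int\bar\rho(t)$ independent of $t$. Let $E$ be the set of times at which $\partial_t\bar\rho+\div(\bar\rho\bar u)\equiv0$. Then there is a pair $(\rho,u)$ such that
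\begin{enumerate}[(i)]
\item $\rho\in C_tL^p$ and $u\in C_tL^{p'}\cap C_tW^{1,\tilde p}$ for every $\tilde p\in\mathcal P$, and $u$ is continuous if $p=1$;
\item $(\rho,u)$ solves \eqref{eq:T} in the sense of distributions;
\item $(\rho,u)(t)=(\bar\rho,\bar u)(t)$ for $t\in E\cup\{0,T\}$;
\item $\|\rho(t)-\bar\rho(t)\|_{L^p}<\e$ for all $t$, and $\rho\ge\min\bar\rho-\e$.
\end{enumerate}
Instead of (iv) one may require
\begin{enumerate}
\item[(iv')] $\|u(t)-\bar u(t)\|_{L^{p'}}<\e$ for all $t$.
\end{enumerate}
\end{thm}

This contains \cite[Theorem 1.2]{MSa}, and by the uniqueness theorem quoted above no larger Sobolev exponent is possible. Taking $\bar\rho(t,x)=\phi(t)h(x)$ gives the statement asked for in \cite{CCK}, although our iteration is not a convex integration scheme of the kind used there.

\begin{proof}[Proof of Theorem~\ref{thm:T}, assuming Theorem~\ref{thm:flex}]
Only sufficiency remains, and we may assume $T=3$. Take $\bar u=0$, $\e=1/2$ and $\bar\rho=\frac12\chi(t)\cos2\pi x_1$, where $\chi\in C_c^\infty((1,2),[0,1])$ and $\chi(3/2)=1$. The set $E$ contains $[0,1]$, $[2,3]$ and $3/2$. Hence $\rho$ is a nonzero solution supported in $1\le t\le 2$, with $\rho\ge-1$. For $p=1$ this also proves the conjecture in (a).
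\end{proof}

\subsection{The transport-diffusion equation}

\begin{thm}\label{thm:TD}
Uniqueness for \eqref{eq:TD} fails for $(p,\tilde p)$ if and only if $d\ge3$ and one of the following holds:
\begin{align}
&\frac1p+\frac1{\tilde p}>1,\qquad p'<d,\qquad \tilde p<\frac d2; \tag{A}\label{eq:A}\\
&p'=d,\qquad \tilde p\le\frac d2. \tag{B}\label{eq:B}
\end{align}
In both cases $u$ can be taken independent of time, and one of the two solutions is stationary.
\end{thm}

\begin{rem}
For $d\ge3$, the range \eqref{eq:A} contains pairs that violate \eqref{eq:range}. For instance, let $d=3$, $p=3$, $\tilde p=4/3$. Then solutions of \eqref{eq:T} are unique for every field in the class, whereas solutions of \eqref{eq:TD} need not be. Our solutions of \eqref{eq:TD} change sign. We do not prove an analogue of Theorem~\ref{thm:flex} for \eqref{eq:TD}.
\end{rem}

\subsection{Comments on the method}

In the proof of Theorem~\ref{thm:flex}, the defect at a given time is, roughly, a mass $\ell^d$ that must be rearranged inside one cube of side $\ell$ within time $\ell^d$. We collect it into balls of radius $\ell^{p'}$, which keeps the $L^p$ norm bounded, and move the balls with speed $\ell^{1-d}$. The cost in $W^{1,\tilde p}$ is $\ell^{1-d+p'(d/\tilde p-1)}$, which is small precisely when $\tilde p<q$. Collecting the mass is the new defect.

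Travelling concentrated blocks come from \cite{MSa,BCDL}. Recursion on cubes, and the idea of treating the cubes at different times, come from \cite{K,BCK}. We add two points. The defect is measured only by its mass and the size of its support, so its shape is irrelevant. Moreover, every flow is later run backwards, so the rest of the density returns to its place. At the endpoint we use the failure of the embedding $W^{1,d}\subset L^\infty$, as suggested in \cite{H}.

The counterexamples in Theorem~\ref{thm:TD} are in the spirit of Serrin's pathological solutions of elliptic equations \cite{Se}. The density is odd across a hyperplane and singular on a Cantor set $\Sigma$ inside it. A drift of size $\dist(x,\Sigma)^{-1}$ carries positive and negative mass away from $\Sigma$ before they can cancel, while the diffusion spreads the mass at no cost in the Sobolev norm of $u$. As in \cite{SSSZ}, we write the drift as the divergence of a skew-symmetric matrix in order to use elliptic theory.

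\subsection{Notation}

We write $\|\cdot\|_s$ for the $L^s$ norm in space, $B_r(x)$ for open balls, and $x=(x_1,x')$. The letters $c,C$ denote positive constants that may change from line to line.

\section{Main proposition and proof of Theorem~\ref{thm:flex}}

\begin{prop}\label{prop:main}
Let $p\in[1,\infty)$. There are constants $M$, and $C_{\tilde p}>0$, $\gamma_{\tilde p}>1/2$ for $\tilde p\in\mathcal P$, with the following property. For every $\eta\in(0,1]$ and every $g\in C^\infty(\Td)$ of zero mean there is an incompressible field $w$ on $[0,1]\times\Td$, with the regularity in Theorem~\ref{thm:flex}(i) and $w(0)=w(1)=0$, such that:
\begin{enumerate}[(a)]
\item $\|w(t)\|_{p'}\le M\eta$ and $\|\nabla w(t)\|_{\tilde p}\le C_{\tilde p}\,\eta^{\gamma_{\tilde p}}$ for all $t$ and all $\tilde p\in\mathcal P$.
\item Equation \eqref{eq:T} with field $w$ has a solution $\vartheta\in C_tL^p$ with
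\[ \vartheta(0)=0,\quad \vartheta(1)=g,\quad \|\vartheta(t)\|_p\le M\eta^{-1}\|g\|_\infty,\quad \vartheta\ge-M\eta^{-1}\|g\|_\infty. \]
\item For every $h\in C^\infty(\Td)$ it has a solution $h_w\in C_tL^p$ with
\[ h_w(0)=h_w(1)=h,\quad \min h\le h_w\le\max h,\quad \|h_w(t)-h\|_1\le M\eta\|\nabla h\|_\infty. \]
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:flex}, assuming Proposition~\ref{prop:main}]
Let $Y_t$ be the flow of $\bar u$. If $(\varrho,v)$ solves \eqref{eq:T}, then so does
\[ \rho(t)=\varrho(t)\circ Y_t^{-1},\qquad u(t)=\bar u(t)+(DY_t\,v(t))\circ Y_t^{-1}. \]
The maps $Y_t$ are smooth and preserve volume, so this transformation preserves the spaces in (i) and changes norms by bounded factors. Replacing $\bar\rho(t)$ by $\bar\rho(t)\circ Y_t$, we may therefore assume that $\bar u=0$. Then $E=\{t:\partial_t\bar\rho(t)\equiv0\}$.

Fix $\tau\in(0,1)$. Call a component of $(0,T)\setminus E$ \emph{short} if its length is less than $\tau$ and both its endpoints belong to $E$. There are only finitely many other components. We cut them into finitely many intervals of length at most $\tau$, which we call \emph{ordinary}.

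For each short or ordinary interval $I=(a,b)$, apply the proposition with $g=\bar\rho(b)-\bar\rho(a)$, $h=\bar\rho(a)$ and a number $\eta=\eta_I$ chosen below. On $I$ set
\[ \rho(t)=h_w(s)+\vartheta(s),\qquad u(t)=|I|^{-1}w(s),\qquad s=(t-a)/|I|. \]
At all other times set $(\rho,u)=(\bar\rho,0)$. This gives (iii). Interpolating the bounds in (c), we have on $I$
\begin{equation}\label{eq:glue}
\begin{gathered}
\|\rho-\bar\rho\|_p\le C\big(\eta_I^{1/p}+\eta_I^{-1}\|g\|_\infty+|I|\big),\qquad \rho\ge\min\bar\rho-M\eta_I^{-1}\|g\|_\infty,\\
\|u\|_{p'}\le M\eta_I|I|^{-1},\qquad \|\nabla u\|_{\tilde p}\le C_{\tilde p}\,\eta_I^{\gamma_{\tilde p}}|I|^{-1},
\end{gathered}
\end{equation}
where $C$ is independent of $I$ and $\tau$.

If $I$ is short, then $\partial_t\bar\rho$ vanishes at both endpoints. Hence $|\partial_t\bar\rho|\le C|I|^2$ on $I$, and $\|g\|_\infty\le C|I|^3$. We take $\eta_I=|I|^2$. Since $\gamma_{\tilde p}>1/2$, the three norms in \eqref{eq:glue} and the quantity $\eta_I^{-1}\|g\|_\infty$ are then bounded by positive powers of $|I|$.

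Enumerate the intervals as $I_1,I_2,\dots$, and let $(\rho^k,u^k)$ be obtained by modifying $(\bar\rho,0)$ on the first $k$ of them only. These pairs have the regularity in (i), and by the last paragraph they converge to $(\rho,u)$ in the corresponding norms. Moreover
\[ \partial_t\rho^k+\div(\rho^ku^k)=\mathbf 1_{\bigcup_{i>k}I_i}\,\partial_t\bar\rho\longrightarrow0\quad\text{in }L^1. \]
This proves (i) and (ii), whatever the choice of $\eta_I$ on the ordinary intervals. On those intervals $\|g\|_\infty\le C\tau$. For small $\tau$, the choice $\eta_I=\tau^{1/2}$ gives (iv), and the choice $\eta_I=\tau|I|$ gives (iv').
\end{proof}

\section{Technical tools}

\subsection{A field that translates a ball}

\begin{lem}\label{lem:W}
Let $r>0$ and $\Lambda\ge1$. There are smooth incompressible fields $W_\xi$ on $\R^d$, depending linearly on $\xi\in\R^d$, which vanish outside $B_r(0)$, equal $\xi$ on $B_{re^{-\Lambda}}(0)$, and satisfy
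\[ |W_\xi|\le C_d|\xi|,\qquad \|\nabla W_\xi\|_s\le C_d|\xi|\,r^{d/s-1}\Lambda^{1/d-1}\quad(1\le s\le d). \]
\end{lem}

\begin{proof}
Fix a smooth $\zeta$ with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. Put $\chi(x)=\zeta(\Lambda^{-1}\log(r/|x|))$ and
\[ W_\xi=\chi\xi+\tfrac1{d-1}\big((x\cdot\nabla\chi)\xi-(\xi\cdot\nabla\chi)x\big). \]
This is the divergence of the skew-symmetric matrix $\frac1{d-1}\chi\,(\xi\otimes x-x\otimes\xi)$, so it is incompressible. It is bounded by $C|\xi|$. Its gradient is supported in $re^{-\Lambda}\le|x|\le r$ and bounded by $C|\xi|/(\Lambda|x|)$. This gives the case $s=d$, and H\"older's inequality gives the others.
\end{proof}

\subsection{Green functions}

The next two lemmas are needed only in Section~\ref{sec:TD}. The first collects standard results; see \cite{GW} and \cite[Section 1]{KKPT}, which allow non-symmetric coefficients, and \cite{CFMS} for (iii) in the symmetric case.

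\begin{lem}\label{lem:G}
Let $d\ge3$, let $D\subset\R^d$ be a bounded Lipschitz domain, and let $S$ be a bounded measurable skew-symmetric matrix field. The operator $-\div((I+S)\nabla)$ has a Dirichlet Green function $G$, and the following hold.
\begin{enumerate}[(i)]
\item $0<G(x,y)\le C|x-y|^{2-d}$. Moreover $G(\cdot,y)\in W^{1,1}_0(D)$, and $\int_D(I+S)\nabla_xG(x,y)\cdot\nabla\phi\,dx=\phi(y)$ for Lipschitz $\phi$ vanishing on $\partial D$.
\item $G(x,\cdot)$ is the Green function of the adjoint operator. Away from the pole, $G$ is continuous, and it vanishes continuously on $\partial D$ in each variable.
\item Positive solutions satisfy Harnack's inequality and the boundary Harnack principle. The latter states the following. Let $z\in\partial D$, let $R\le R_0(D)$, and let $h_1,h_2$ be positive solutions of the equation, or of its adjoint, in $D\cap B_{2R}(z)$, vanishing continuously on $\partial D\cap B_{2R}(z)$. Then $\sup h_1/h_2\le C\inf h_1/h_2$ on $D\cap\overline{B_R(z)}$.
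\end{enumerate}
The constants depend only on $D$ and $\|S\|_\infty$.
\end{lem}

\subsection{An endpoint estimate for the heat equation}

The following argument is due to Meyer \cite{Me}.

\begin{lem}\label{lem:heat}
Let $d'\le p<\infty$ and $1/m=1/p+1/d$. Put $X=L^{m,\infty}(\Td)$ if $m>1$, and $X=L^1(\Td)$ if $m=1$. Then
\[ \Big\|\int_0^t\div e^{s\Delta}F(t-s)\,ds\Big\|_{L^{p,\infty}}\le C\sup_{s\le t}\|F(s)\|_X . \]
\end{lem}

\begin{proof}
Normalize the supremum to $1$. The operator $\div e^{s\Delta}$ has norm at most $Cs^{-1/2}$ on $X$, and at most $Cs^{-1-d/(2p)}$ from $X$ to $L^\infty$. Split the integral at $s=a$. The first part is at most $Ca^{1/2}$ in $X$, and the second is at most $Ca^{-d/(2p)}$ in $L^\infty$. Given $\lambda>0$, choose $a$ so that the latter bound equals $\lambda/2$. The set where the integral exceeds $\lambda$ in modulus then has measure at most $C(a^{1/2}/\lambda)^m=C\lambda^{-p}$.
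\end{proof}

\section{The perturbations}\label{sec:pert}

Fix $p,\eta,g$ as in Proposition~\ref{prop:main}. We may assume $g\not\equiv0$. In this section and the next, constants do not depend on $\eta$, $g$ or $j$.

\subsection{Parameters}

For $j\ge0$ set
\[ n_j=2(j+1),\qquad \ell_{j+1}=\frac{\ell_j}{n_j},\qquad \theta_0=1,\qquad\theta_{j+1}=\frac{\theta_j}{N_j},\qquad \tau_j=2^{-d}8^{-j}\theta_j, \]
where the remaining parameters are as follows:
\[
\begin{array}{c|c|c|c|c|c}
 &\ell_0&N_j&\theta_j&r_j&\Lambda_j\\ \hline
p>1&1&n_j^d&\ell_j^d&c_0(\eta2^j\theta_j)^{p'/d}&1\\
p=1&1/\lceil1/\eta\rceil&2&2^{-j}&\ell_j/(2n_j^2)&\text{large}
\end{array}
\]
Note that $\ell_j=\ell_0/(2^jj!)$ decays faster than any exponential. If $p>1$, the sequence $2^{jp'/d}n_j^2\ell_j^{p'-1}$ is therefore bounded. So we can fix $c_0=c_0(d,p)\in(0,1]$ such that, in both cases,
\begin{equation}\label{eq:rj}
r_j\le \ell_j/(2n_j^2)\qquad\text{for all }j.
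\end{equation}
For $p=1$, the numbers $\Lambda_j$ are chosen in Lemma~\ref{lem:w}.

\subsection{Approximate solutions}

A \emph{$j$-region} is a union $\Omega$ of $\theta_j\ell_j^{-d}$ cubes from a (possibly translated) grid of mesh $\ell_j$. Thus $|\Omega|=\theta_j$. Cutting each cube into $n_j^d$ \emph{small cubes} and grouping these, we can partition $\Omega$ into $N_j$ regions of level $j+1$. The number $\sigma>0$ in the next definition is fixed below.

\begin{defi}
A \emph{$j$-transfer} consists of a closed time interval $I$ of length $\tau_j$, a $j$-region $\Omega$, and two bounded functions $g^-,g^+\ge0$ that vanish outside $\Omega$, have the same integral on each cube of $\Omega$, and satisfy $\int g^\pm\le\sigma\theta_j$.

An \emph{approximate solution of level $j$} consists of a bounded nonnegative $\rho_j\in C([0,1],L^p)$, a smooth incompressible field $w_j$, and finitely many $j$-transfers with non-overlapping intervals, such that:
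\begin{itemize}
\item outside these intervals, $\rho_j$ is transported by the flow of $w_j$;
\item on each of these intervals $I=[a,b]$ we have $w_j=0$ and
\begin{equation}\label{eq:interp}
\rho_j(t)=h+(1-s)g^-+sg^+,\qquad s=(t-a)/\tau_j,
\end{equation}
for some time-independent $h\ge0$, called the \emph{background}.
\end{itemize}
\end{defi}

We start with level $0$. Take a smooth partition of unity $\chi_1,\dots,\chi_{2^d}$ with $|\nabla\chi_i|\le C/\ell_0$, such that each $\chi_i$ vanishes near the faces of a translated grid of mesh $\ell_0$. Put $g_i=\div(\chi_i\nabla\Delta^{-1}g)$. Then $\sum g_i=g$, and $g_i$ has zero integral on each cube of the $i$-th grid. Since $\|\nabla\Delta^{-1}g\|_\infty\le C\|g\|_\infty$, we have
\[ |g_i|\le\sigma:=C\|g\|_\infty/\ell_0 . \]
Let $w_0=0$, and let $\rho_0$ go from $2^d\sigma$ to $2^d\sigma+g$ through the $2^d$ consecutive transfers $(g^-,g^+)=(\sigma,\sigma+g_i)$, with $\Omega=\Td$. The backgrounds are nonnegative, and
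\begin{equation}\label{eq:rho0}
0\le\rho_0\le2^{d+1}\sigma\le C\eta^{-1}\|g\|_\infty .
\end{equation}

\begin{lem}[Splitting]\label{lem:split}
Let $f^\pm\ge0$ be bounded and vanish outside a $j$-region $\Omega$. Assume that they have the same integral on each small cube, and that $\int f^\pm\le\sigma\theta_j$. Let $h\ge0$ be bounded. Then one can pass from $h+f^-$ to $h+f^+$ in time $\tau_j/4$ by $2N_j$ consecutive $(j+1)$-transfers, with regions in $\Omega$ and nonnegative backgrounds. The density never exceeds $h+f^-+f^+$.
\end{lem}

\begin{proof}
Partition $\Omega$ into $N_j$ regions of level $j+1$, and let $m_k$ be the mass of $f^\pm$ in the $k$-th one. Divide the restriction of $(f^-,f^+)$ to this region into $\lceil m_k/(\sigma\theta_{j+1})\rceil$ equal summands. The total number of summands is at most $N_j+\theta_j/\theta_{j+1}=2N_j$. Adding zero pairs if necessary, we obtain $f^\pm=\sum_{i=1}^{2N_j}f_i^\pm$, where each pair is admissible for a $(j+1)$-transfer. Perform these in order. The $i$-th background is $h+\sum_{k<i}f_k^++\sum_{k>i}f_k^-$, and the total time is $2N_j\tau_{j+1}=\tau_j/4$.
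\end{proof}

\subsection{Definition of the perturbations}

Given $(\rho_j,w_j)$, we obtain $(\rho_{j+1},w_{j+1})$ by modifying it only on the intervals of its transfers. Fix one transfer $(I,\Omega,g^-,g^+)$, with background $h$.

Let $Q_k$ be the small cubes of $\Omega$ and $x_k$ their centres. Let $o_k$ be the lowest corner of the cube of $\Omega$ that contains $Q_k$, and put $y_k=o_k+(x_k-o_k)/n_j$. Let $b$ be the uniform probability density on the ball of radius $r_je^{-\Lambda_j}$ about the origin. With $c_k^\pm=\int_{Q_k}g^\pm$, define
\[ A^\pm=\sum_kc_k^\pm\,b(\cdot-x_k),\qquad B^\pm=\sum_kc_k^\pm\,b(\cdot-y_k). \]
By \eqref{eq:rj}, the part of $B^\pm$ in any cube of $\Omega$ lies in the small cube at its lowest corner. Hence Lemma~\ref{lem:split} applies to each of the pairs $(g^-,A^-)$, $(B^-,B^+)$ and $(A^+,g^+)$.

On an interval of length $\tau_j/8$, let $\kappa(t)$ decrease smoothly from $1$ to $1/n_j$, be constant near the endpoints, and satisfy $|\dot\kappa|\le C/\tau_j$. Using Lemma~\ref{lem:W} with $r=r_j$ and $\Lambda=\Lambda_j$, set
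\[ z_k(t)=o_k+\kappa(t)(x_k-o_k),\qquad v(t,x)=\sum_kW_{\dot z_k(t)}(x-z_k(t)). \]
By \eqref{eq:rj}, the balls $B_{r_j}(z_k(t))$ are disjoint and contained in $\Omega$. So the flow of $v$ is the identity outside $\Omega$, and it translates the support of $b(\cdot-x_k)$ rigidly to that of $b(\cdot-y_k)$. Let $X$ be its final map and $\tilde h=h\circ X^{-1}$.

On $I$ we let $\rho_{j+1}$ evolve in five phases:
\begin{equation}\label{eq:phases}
h+g^-\ \Longrightarrow\ h+A^-\ \longrightarrow\ \tilde h+B^-\ \Longrightarrow\ \tilde h+B^+\ \longrightarrow\ h+A^+\ \Longrightarrow\ h+g^+ .
\end{equation}
Each double arrow is given by Lemma~\ref{lem:split}, with $w_{j+1}=0$. The first single arrow is transport by $w_{j+1}=v$. The second is transport by the time reversal of $v$, whose final map is $X^{-1}$. The durations add up to $\tau_j$, and the first and last states agree with \eqref{eq:interp}. Thus $(\rho_{j+1},w_{j+1})$ is an approximate solution of level $j+1$.

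Induction on the level gives the following for all $k\ge j$.
\begin{enumerate}
\item[(L1)] Outside the interiors of the intervals of the $j$-transfers, $(\rho_k,w_k)=(\rho_j,w_j)$.
\item[(L2)] On the interval $I$ of a $j$-transfer with region $\Omega$, both $\rho_k-\rho_j$ and $w_k$ vanish outside $\Omega$. The flow map of $w_k$ across the whole of $I$ is the identity.
\end{enumerate}

\subsection{Estimates on the perturbations}

\begin{lem}[The density]\label{lem:rho}
For $H\ge0$ let $\Phi_j(H)=\sup_t\|(\rho_j(t)-H)_+\|_p$. Then
\[ \Phi_{j+1}(H)\le\Phi_j(H)+C2^{-j}\eta^{-1}\|g\|_\infty . \]
\end{lem}

\begin{proof}
The functions $A^\pm,B^\pm$ have $L^p$ norm at most $\beta_j:=\sigma\theta_j\|b\|_p$. If $p>1$, then $\beta_j\le C\sigma\theta_jr_j^{-d/p'}\le C\sigma2^{-j}/\eta$. If $p=1$, then $\beta_j=\sigma2^{-j}$. In both cases $\beta_j\le C2^{-j}\eta^{-1}\|g\|_\infty$.

At each time in \eqref{eq:phases}, the density is at most the sum of two functions. The first is $h+g^-$ or $h+g^+$, composed with a volume-preserving diffeomorphism. The second has $L^p$ norm at most $2\beta_j$. Since $h+g^\pm$ are the values of $\rho_j$ at the endpoints of $I$, the claim follows.
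\end{proof}

\begin{lem}[The field]\label{lem:w}
Put $\gamma_{\tilde p}=p'(1/\tilde p-1/d)$ if $p>1$, and $\gamma_d=1$ if $p=1$. For a suitable choice of the $\Lambda_j$ and all $\tilde p\in\mathcal P$, we have $\gamma_{\tilde p}>1/2$ and
\[ \sum_j\sup_t\|w_{j+1}-w_j\|_{p'}\le C\eta,\qquad \sum_j\sup_t\|\nabla(w_{j+1}-w_j)\|_{\tilde p}\le C_{\tilde p}\,\eta^{\gamma_{\tilde p}} . \]
\end{lem}

\begin{proof}
At each time, $w_{j+1}-w_j$ is zero or equals $\pm v$ for a single transfer. Also $|\dot z_k|\le C\ell_j/\tau_j\le C8^j\ell_j/\theta_j$.

Let $p>1$ and $\gamma=\gamma_{\tilde p}$. There are $n_j^d$ terms in $v$, so Lemma~\ref{lem:W} gives
\begin{align*}
\|v\|_{p'}&\le Cn_j^d8^j\ell_j\theta_j^{-1}r_j^{d/p'}\le C\eta\,n_j^d16^j\ell_j,\\
\|\nabla v\|_{\tilde p}&\le Cn_j^d8^j\ell_j^{1-d}r_j^{d/\tilde p-1}\le C\eta^\gamma\, n_j^d8^j2^{j\gamma}\ell_j^{\,d\gamma-(d-1)} .
\end{align*}
The definition of $q$ can be written as $p'(1/q-1/d)=(d-1)/d$. Hence $\tilde p<q$ gives $d\gamma>d-1$. So $\gamma>1/2$ and both series converge.

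Let $p=1$. The terms in $v$ have disjoint supports, so $\|v\|_\infty\le C16^j\ell_j\le C\eta\,8^j/j!$. By Lemma~\ref{lem:W}, $\|\nabla v\|_d\to0$ as $\Lambda_j\to\infty$, uniformly in time. We choose $\Lambda_j$ so that $\|\nabla v\|_d\le2^{-j}\eta$. No other estimate depends on $\Lambda_j$.
\end{proof}

\section{Proof of the main proposition}

\subsection{The field}
By Lemma~\ref{lem:w}, the smooth fields $w_j$ converge to an incompressible field $w$ with the required regularity, and (a) holds. For $p=1$ the convergence is uniform. By (L1), $w(0)=w(1)=0$.

\subsection{The density}
Lemma~\ref{lem:rho} with $H=0$ and \eqref{eq:rho0} give $\|\rho_j(t)\|_p\le C\eta^{-1}\|g\|_\infty$. Let $i\le j\le k$ and $H_i=\sup\rho_i$, so that $\Phi_i(H_i)=0$. By (L1) and (L2), $\rho_k(t)-\rho_j(t)$ vanishes outside a set of measure $\theta_j$. Both densities are nonnegative, so
\begin{align*}
\|\rho_k(t)-\rho_j(t)\|_p&\le H_i\theta_j^{1/p}+\Phi_j(H_i)+\Phi_k(H_i)\\
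&\le H_i\theta_j^{1/p}+C2^{-i}\eta^{-1}\|g\|_\infty .
\end{align*}
Choosing first $i$ and then $j$ large, we see that $\rho_j$ converges in $C_tL^p$ to some $\rho\ge0$. It satisfies $\rho(0)=2^d\sigma$ and $\rho(1)=2^d\sigma+g$.

The defect $f_j=\partial_t\rho_j+\div(\rho_jw_j)$ equals $(g^+-g^-)/\tau_j$ on the interval of a transfer, and it vanishes at other times. Since $g^+-g^-$ has zero integral on each cube of side $\ell_j$ in $\Omega$,
\[ \Big|\int f_j(t)\,\phi\Big|\le C\frac{\sigma\theta_j\ell_j}{\tau_j}\|\nabla\phi\|_\infty\le C\sigma8^j\ell_j\|\nabla\phi\|_\infty\longrightarrow0 \]
for smooth $\phi$. As $\rho_jw_j\to\rho w$ in $C_tL^1$, the pair $(\rho,w)$ solves \eqref{eq:T}. Constants are solutions too, so $\vartheta=\rho-2^d\sigma$ satisfies (b).

\subsection{The background}
Let $X^j_t$ be the flow of $w_j$. For smooth $h$, the function $h_j(t)=h\circ(X_t^j)^{-1}$ solves \eqref{eq:T} with field $w_j$. By (L1) and (L2), $h_j(1)=h$, and for $k\ge j$ the difference $h_k(t)-h_j(t)$ vanishes outside a set of measure $\theta_j$. So $h_j$ converges in $C_tL^p$ to a solution $h_w$ with field $w$, and $\min h\le h_w\le\max h$. Finally,
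\[ \|h_j(t)-h\|_1=\|h-h\circ X^j_t\|_1\le\|\nabla h\|_\infty\int_0^1\|w_j(s)\|_1\,ds\le C\eta\|\nabla h\|_\infty . \]
This proves (c) and Proposition~\ref{prop:main}. \qed

\section{Proof of Theorem~\ref{thm:TD}}\label{sec:TD}

\subsection{Uniqueness}

The arguments here are classical. Suppose that $(d,p,\tilde p)$ is outside the range of the theorem. Then one of the three cases below occurs. Let $\rho\in C_tL^p$ solve \eqref{eq:TD} with $\rho(0)=0$, so that
\begin{equation}\label{eq:duh}
\rho(t)=-\int_0^t\div e^{(t-s)\Delta}(\rho u)(s)\,ds .
\end{equation}

\emph{Case 1: $\tilde p\ge p'$.} By the commutator lemma \cite[Lemma II.1]{DL}, the spatial mollifications $\rho_\delta$ solve \eqref{eq:TD} with a right-hand side $r_\delta$ that tends to $0$ in $L^1_{t,x}$. Since $\|\rho_\delta(t)\|_1\le\|r_\delta\|_{L^1_{t,x}}$, we get $\rho=0$.

\emph{Case 2: $p'>d$ or $\tilde p>d/2$.} Then $u\in C_tL^m$ for some $m>d$ with $m\ge p'$. By \eqref{eq:duh},
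\[ \|\rho(t)\|_{m'}\le C\int_0^t(t-s)^{-\frac12-\frac d{2m}}\|u(s)\|_m\|\rho(s)\|_{m'}\,ds . \]
The kernel is integrable, so $\rho=0$.

\emph{Case 3: $p'<d$ and $\tilde p\ge d/2$, or $d=p=2$.} By Sobolev embedding $u\in C_tY$, where $Y=L^d$ in the first alternative. In the second we take $Y=L^{2,1}$, which contains $W^{1,1}(\mathbb T^2)$. Mollifying, write $u=u_1+u_2$ with $\|u_1\|_{C_tY}\le\delta$ and $u_2$ bounded. H\"older's inequality in Lorentz spaces gives $\|\rho u_1\|_X\le C\delta\|\rho\|_{L^{p,\infty}}$, with $X$ as in Lemma~\ref{lem:heat}. That lemma and \eqref{eq:duh} yield
\[ \|\rho(t)\|_{L^{p,\infty}}\le C\big(\delta+t^{1/2}\|u_2\|_{L^\infty_{t,x}}\big)\sup_{s\le t}\|\rho(s)\|_{L^{p,\infty}} . \]
For small $\delta$, it follows that $\rho$ vanishes on a time interval whose length depends only on $u$. Repeating the argument gives $\rho=0$.

\subsection{From a lower bound on the Green function to non-uniqueness}

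From now on $d\ge3$ and $p>1$. Let
\[ D=(0,\tfrac12)\times(-\tfrac14,\tfrac14)^{d-1},\qquad x_0=\tfrac14e_1 . \]
We will choose a compact set $\Sigma\subset\{x_1=0\}$ with $\mathcal H^{d-1}(\Sigma)=0$, and a bounded map $H=(H_2,\dots,H_d)$. The map $H$ is odd in $x_1$ and smooth outside $\Sigma$. Both $\Sigma$ and the support of $H$ lie in $\overline{B_{1/8}(0)}$. We set
\begin{equation}\label{eq:uH}
u=(\div' H,\,-\partial_1H),\qquad S_{1i}=-S_{i1}=H_i\quad(i\ge2),
\end{equation}
with all other entries of $S$ equal to zero. Then $u_i=\sum_j\partial_jS_{ij}$, so that $\div u=0$ and
\[ \div((I\pm S)\nabla f)=\Delta f\mp u\cdot\nabla f . \]
Almost every line parallel to a coordinate axis misses $\Sigma$. Hence pointwise derivatives of $H$ and $u$ are distributional derivatives as soon as they are integrable.

Reflections in the faces of $D$ extend $u$ to an incompressible field on $\Td$, which is again the divergence of a bounded skew-symmetric matrix $S$. Near $\{x_1=0\}$ this agrees with \eqref{eq:uH}, and near the other faces $u$ vanishes.

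Let $G$ be the Green function of Lemma~\ref{lem:G}. Since $u$ is smooth in $D$, the function $G(x_0,\cdot)$ is a classical solution of $\Delta h+u\cdot\nabla h=0$ in $D\setminus\{x_0\}$.

\begin{lem}\label{lem:martin}
Let $u\in L^{p'}$ be as above, and let $\nu$ be a probability measure on $\Sigma$. Let $\omega>0$ be increasing on $(0,\infty)$, with $\omega(2s)\le C\omega(s)$, and with $s/\omega(s)\to0$ as $s\to0$. Assume that, for some $r_1>0$,
\begin{gather}
G(x_0,z+se_1)\ge c\,\omega(s)\qquad\text{for }z\in\Sigma,\ 0<s\le r_1,\label{eq:low}\\
F(x):=\int_\Sigma\frac{|x-z|^{2-d}}{\omega(|x-z|)}\,d\nu(z)\in L^p_{\rm loc}(\R^d).\label{eq:F}
\end{gather}
Then \eqref{eq:TD} has a stationary solution $\rho_*\in L^p(\Td)$, and a different solution in $C_tL^p$ with the same initial datum.
\end{lem}

\begin{proof}
\emph{Step 1: a uniform bound.} We may assume $r_1\le\min\{1/32,R_0(D)\}$. For $0<s\le r_1$ define
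\[ K_s(x,z)=\frac{G(x,z+se_1)}{G(x_0,z+se_1)},\qquad \rho_s(x)=\int_\Sigma K_s(x,z)\,d\nu(z). \]
We claim that
\begin{equation}\label{eq:K}
K_s(x,z)\le C\,\frac{|x-z-se_1|^{2-d}}{\omega(|x-z-se_1|)} .
\end{equation}
If $|x-z|<4s$, this follows from Lemma~\ref{lem:G}(i), \eqref{eq:low} and the doubling property of $\omega$. Otherwise put $R=\min\{|x-z|/4,r_1\}\ge s$. Neither $x$ nor $x_0$ lies in $B_{2R}(z)$. Applying the boundary Harnack principle to $G(x,\cdot)$ and $G(x_0,\cdot)$, we get
\[ K_s(x,z)\le CK_R(x,z)\le C|x-z|^{2-d}/\omega(R). \]
Since $R$, $|x-z|$ and $|x-z-se_1|$ are comparable, \eqref{eq:K} follows.

Thus $0\le\rho_s(x)\le CF(x-se_1)$. Along a sequence $s\to0$, the functions $\rho_s$ converge weakly in $L^p(D)$ to some $\rho_*$. Since $K_s(x_0,z)=1$, Harnack's inequality gives $\rho_s\ge c$ on a fixed ball about $x_0$. Hence $\rho_*\not\equiv0$.

\emph{Step 2: the equation.} Let $\phi\in C^\infty(\overline D)$ vanish on $\partial D$. Integrating by parts in Lemma~\ref{lem:G}(i) gives
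\[ -\int_DG(x,y)(\Delta\phi+u\cdot\nabla\phi)(x)\,dx=\phi(y). \]
To justify the integration by parts, replace $G(\cdot,y)$ by $(G(\cdot,y)-\delta)_+$, which has compact support in $D$, and let $\delta\to0$. Therefore
\[ \Big|\int_D\rho_s(\Delta\phi+u\cdot\nabla\phi)\Big|\le\int_\Sigma\frac{|\phi(z+se_1)|}{G(x_0,z+se_1)}\,d\nu(z)\le C\|\nabla\phi\|_\infty\frac{s}{\omega(s)}\longrightarrow0 . \]
As $u\in L^{p'}$, we obtain $\int_D\rho_*(\Delta\phi+u\cdot\nabla\phi)=0$.

Extend $\rho_*$ to $\Td$ by odd reflection in all faces of $D$. Given a test function on $\Td$, only its part that is odd across all faces contributes to the weak formulation, and this part vanishes on $\partial D$. So $\rho_*$ is a nonzero stationary solution of \eqref{eq:TD} with zero mean.

\emph{Step 3: the second solution.} The form $\int(I+S)\nabla f\cdot\nabla\phi$ on $H^1(\Td)$ generates a strongly continuous semigroup $P_t$ on $L^2$. By Poincar\'e's inequality, $P_tf\to\int f$ as $t\to\infty$. Because $S$ is skew-symmetric, testing with increasing functions of $P_tf$ shows that $P_t$ contracts every Lebesgue norm. By density, $P_t$ is strongly continuous on $L^p$, and $P_tf\to\int f$ in $L^p$.

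For bounded $f$, the function $P_tf$ solves \eqref{eq:TD} in distributions. Since $u\in L^{p'}$, the same holds for all $f\in L^p$. So $P_t\rho_*\in C_tL^p$ is a solution with datum $\rho_*$, and it tends to zero as $t\to\infty$. By the semigroup property, $P_t\rho_*\ne\rho_*$ for every $t>0$.
\end{proof}

\subsection{The range \eqref{eq:A}}

Condition \eqref{eq:A} says that $\tilde p<p'<d$ and $2\tilde p<d$. So we can choose a real number $k$ with
\[ \max\{2\tilde p,p'\}<k<\min\{2p',d\}. \]
In particular $2<k<d$. The inequality $k<2p'$ is equivalent to $p(k-2)<k$. We fix $\alpha\in(0,1)$ with $p(k-2+\alpha)<k$.

Write $x=(x_1,x_2,x'')$, and let $r_0>0$ be small. Let
\[ \Sigma\subset\{x_1=x_2=0\}\cap B_{r_0}(0) \]
be a product of $d-2$ self-similar Cantor sets, each of dimension $(d-k)/(d-2)\in(0,1)$, and let $\nu$ be its natural probability measure. With $\delta(x)=\dist(x,\Sigma)$, we have
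\[ \nu(B_R(x))\le CR^{d-k},\qquad |\{\delta<R\}|\le CR^k\quad(R\le1). \]
In particular $\delta^{-a}$ is locally integrable for $a<k$.

A regularized distance from $\Sigma$ \cite[Chapter VI, Theorem 2]{St} provides a smooth cut-off $\zeta$ on $\{x_1>0\}$ with the following properties:
\begin{itemize}
\item $\zeta=1$ on $\{\delta\le2x_1,\ x_1\le r_0\}$;
\item $\zeta=0$ outside $\{\delta\le C_dx_1,\ x_1\le2r_0\}$;
\item $|\nabla^m\zeta|\le C_mx_1^{-m}$ for every $m$.
\end{itemize}
For a large constant $A$, define
\[ H_2=A\,\zeta\,\frac{x_2}{x_1},\qquad H_3=\dots=H_d=0, \]
and extend oddly in $x_1$. If $r_0$ is small, $H$ is supported in $\overline{B_{1/8}(0)}$. On the support of $\zeta$ we have $|x_2|\le\delta\le C_dx_1$. So $H$ is bounded and smooth outside $\Sigma$, and
\[ |u|\le C\delta^{-1},\qquad|\nabla u|\le C\delta^{-2}. \]
Hence $u\in L^{p'}\cap W^{1,\tilde p}$.

Take $\omega(s)=s^\alpha$. Summing over dyadic annuli gives $F\le C\delta^{2-k-\alpha}$, so \eqref{eq:F} holds.

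It remains to prove \eqref{eq:low}. Fix $z=(0,z')\in\Sigma$, and set
\[ y=\frac{x'-z'}{x_1},\qquad m=1-|y|^2,\qquad \psi=x_1^\alpha m^3 \]
on the cone $\Gamma=\{|y|<1,\ 0<x_1<r_0\}$. On $\Gamma$ we have $\zeta=1$, and therefore
\[ u\cdot\nabla=Ax_1^{-2}(x_1\partial_1+x_2\partial_2). \]
Since $z_2=0$, we find $(x_1\partial_1+x_2\partial_2)m=2|y''|^2\ge0$. Thus
\[ u\cdot\nabla\psi\ge A\alpha\,x_1^{\alpha-2}m^3 . \]
Next, $|\nabla m|^2\ge4(1-m)x_1^{-2}$. All terms of $\Delta\psi$ other than $6x_1^\alpha m|\nabla m|^2$ are bounded by $Cx_1^{\alpha-2}m^2$. Altogether,
\[ \Delta\psi+u\cdot\nabla\psi\ge x_1^{\alpha-2}\,m\,\big(24-C_1m+A\alpha m^2\big), \]
where $C_1$ depends only on $d$. We fix $A\ge C_1^2/(96\alpha)$, which makes the right-hand side nonnegative.

The function $\psi$ is continuous on $\overline\Gamma$, and it vanishes on $\partial\Gamma$ except on the top $\{x_1=r_0\}$. As $z$ varies, these tops stay in a compact subset of $D\setminus\{x_0\}$, on which $G(x_0,\cdot)$ is bounded below. The maximum principle gives $G(x_0,\cdot)\ge c\psi$ in $\Gamma$, with $c$ independent of $z$. On the axis $y=0$ this is \eqref{eq:low}. Lemma~\ref{lem:martin} now applies.

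\subsection{The range \eqref{eq:B}}

Take $\Sigma=\{0\}$ and let $\nu$ be the Dirac mass. Put $L=\log(1/|x|)$ and $\xi=x_1^2/|x|^2$. Let $\zeta\in C_c^\infty(B_{1/8}(0))$ be radial and equal to $1$ near the origin. Define
\[ H=A\,\zeta\,\frac{x_1x'}{|x|^2L},\qquad A=d(d+2). \]
Then $|u|\le C|x|^{-1}L^{-1}$ and $|\nabla u|\le C|x|^{-2}L^{-1}$. Since $d/2>1$, we get $u\in L^d\cap W^{1,d/2}$.

Take $\omega(s)=s\log(e+1/s)$. Then $F=|x|^{1-d}/\log(e+1/|x|)$, which belongs to $L^{d'}_{\rm loc}=L^p_{\rm loc}$.

To prove \eqref{eq:low}, let $\psi=x_1(L+d\,\xi)$. Near the origin, direct computation gives
\begin{gather*}
\Delta(x_1L)=-d\,\frac{x_1}{|x|^2},\qquad \Delta(x_1\xi)=\frac{x_1}{|x|^2}\big(6-2(d+2)\xi\big),\\
u_1=\frac{Ax_1}{|x|^2L}\big(d-3+2\xi+O(L^{-1})\big).
\end{gather*}
Moreover $u\cdot\nabla\psi=u_1L+O(x_1|x|^{-2}L^{-1})$. By the choice of $A$ the terms in $\xi$ cancel, and
\[ \Delta\psi+u\cdot\nabla\psi=\frac{x_1}{|x|^2}\big(5d+A(d-3)+O(L^{-1})\big)\ge0 \]
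in $D\cap B_{r_1}(0)$, for small $r_1$.

The function $\psi$ is continuous on the closed half-ball and vanishes on its flat part. The field $u$ is smooth up to $\{x_1=0\}$ away from the origin. So Hopf's lemma gives $G(x_0,x)\ge cx_1\ge c'\psi(x)$ on the spherical part. By the maximum principle, $G(x_0,\cdot)\ge c'\psi$ in the half-ball. This implies \eqref{eq:low}, and Lemma~\ref{lem:martin} completes the proof of Theorem~\ref{thm:TD}. \qed

\end{document}
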